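\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Oh}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fV}{\mathfrak V}
\newcommand{\tX}{\widetilde X}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ob}{ob}

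\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Smoothing Fano 3-folds with isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Fano 3-fold with isolated canonical singularities is smoothable if and only if each of its singular points is smoothable, and that the local smoothing components can be prescribed arbitrarily. We also treat log terminal 3-folds whose anticanonical system has a mild fixed part, and we give a partial smoothing theorem in every dimension. No complete intersection hypothesis is made.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
This paper asks how far the smoothability of a Fano variety is decided by its singular points. The terminology is fixed in \S\ref{basic}.

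A del Pezzo surface with quotient singularities has no local-to-global obstructions to deformation \cite{HaP}. For a Fano 3-fold $X$, the obstruction space $H^2(X,T_X)$ can be nonzero. Nevertheless, $X$ is smoothable if its singularities are Gorenstein terminal (Namikawa \cite{Nam}), isolated canonical hypersurface singularities (Friedman--Laza \cite{FL}), or isolated log canonical complete intersections (Tenie \cite{Ten}). Sano \cite{San} treats the non-Gorenstein terminal case, and \cite{CHP} treats a class of toric 3-folds. In the other direction, Petracci \cite{Pet} found Fano 3-folds with non-isolated canonical singularities which are locally smoothable but not smoothable.

Terminal 3-fold points and complete intersections have smooth deformation spaces. For a general isolated canonical singularity, the deformation space may be reducible or nonreduced, and there may be no smoothing at all. Our main result covers all such singularities.

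\begin{thm}\label{main}
A Fano 3-fold $X$ with isolated canonical singularities is smoothable if and only if each of its singular points is smoothable.

More precisely, choose a smoothing component $Z_p\subset\Def(X,p)$ for each singular point $p$. Then the preimage of $\prod Z_p$ under $\Def(X)\to\prod\Def(X,p)$ is a union of smoothing components of $\Def(X)$.
\end{thm}

The preimage contains the origin, so every choice of the $Z_p$ is realised by a global smoothing.

\subsection{}
Our starting point was the work of Coughlan and Sano \cite{CS}. They ask whether the projective cone over a K3 surface is smoothable whenever its vertex is. This is a local-to-global question for a Gorenstein 3-fold with ample anticanonical class and one singular point. By Ishii \cite{Ish}, a normal Gorenstein 3-fold with ample anticanonical class and isolated singularities is either a cone over a K3 or abelian surface, or has canonical singularities. We do not consider the cones here. Theorem \ref{main} answers the question for all the other 3-folds in this class.

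\subsection{}
The method also applies to worse singularities, and in higher dimension.

\begin{thm}\label{klt}
Let $X$ be a Fano 3-fold with isolated log terminal singularities. Suppose that $|{-K_X}|$ is non-empty, and that its fixed part is reduced and has normal crossings outside a finite set. Then the conclusions of Theorem \ref{main} hold for $X$.
\end{thm}

The hypothesis is satisfied if $|{-K_X}|$ has no fixed component, or if $(X,D)$ is log canonical for some $D\in|{-K_X}|$.

\begin{thm}\label{higher}
Let $X$ be a Gorenstein Fano variety of dimension $n\ge3$ with isolated singularities, and suppose that $|{-K_X}|$ is base point free. If each singular point is smoothable, then $X$ deforms to a Fano variety with terminal singularities.
\end{thm}

These three theorems are proved in Section \ref{global}, and some consequences are listed in Section \ref{special}.

\subsection{}
Namikawa and Steenbrink \cite{Nam,NS} introduced the idea of using vanishing theorems on a resolution to find global first order deformations which improve the singularities. We use this idea too. But a first order deformation of an obstructed singularity need not extend, so we replace the search for a smoothing direction by a dimension count.

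To a Koll\'ar component $S$ over a singular point we attach a subspace $I_S\subset T^1$, which contains the first order deformations preserving a resolution that extracts $S$. An anticanonical divisor through the point lets us show that $I_S$, together with similar subspaces at the other points, surjects onto $H^2(X,T_X)$. The count is completed by the following local result, proved in Section \ref{local}.

\begin{thm}\label{dim}
Let $(X,p)$ be an isolated log terminal singularity of dimension $n\ge3$, and $S$ a Koll\'ar component with log discrepancy $A_X(S)<n\ord_S(\fm_p)$. Then $\dim Z>\dim I_S$ for every smoothing component $Z$ of $(X,p)$.
\end{thm}

\subsection{}
The ground field is $\C$. Germs and deformations are analytic, and $\Delta$ is a small disc with coordinate $t$.

\section{Isolated log terminal singularities}

\subsection{Basic properties}\label{basic}
A \emph{Fano variety} is a projective variety $X$ with log terminal singularities and $-K_X$ ample. All our varieties have isolated singularities and dimension $n\ge3$. We write $\Def$ for the base of a miniversal deformation. A \emph{smoothing component} is an irreducible component of $\Def$ whose general fibre is smooth. Versality is an open condition, both for compact spaces and for isolated singularities \cite{Fle}.

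In the rest of this section, $(X,p)$ is a log terminal germ and $U=X\setminus\{p\}$. The index one cover of $X$ is Cohen--Macaulay of dimension $\ge3$, so it deforms along with $X$. Hence every deformation is $\Q$-Gorenstein, and the sheaves $\Oh(mK)$ are flat and commute with base change (cf.~\cite[Ch.~2]{Kol}). Since $X$ has depth $\ge3$, we have $T^1_X=H^1(U,T_U)$ by \cite{Sch}.

Let $\cX\subset\C^N\times\Delta$ be a smoothing of $X$, with equations $F=(F_1,\dots,F_m)$ in the variables $x,t$. The module $T^1_{\cX/\Delta}$ consists of the tuples $G=(G_j)$ for which $F+\epsilon G$ is a first order deformation of $\cX/\Delta$, modulo the tuples $\xi(F)+PF$. Here $\xi=\sum\xi_i\,\partial/\partial x_i$ and $P$ is a matrix of functions. For depth reasons again,
\[T^1_{\cX/\Delta}=H^1(\cX\setminus\{p\},T_{\cX/\Delta}).\]
A \v Cech cocycle $(\xi_{\lambda\lambda'})$ corresponds to the tuple
\begin{equation}\label{cech}
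G_j=\sum_i h_{i\lambda}\frac{\partial F_j}{\partial x_i},\qquad\text{where}\quad \xi_{\lambda\lambda'}(x_i)=h_{i\lambda'}-h_{i\lambda}.
\end{equation}
The module $T^1_{\cX/\Delta}$ has finite length, and restriction embeds $T^1_{\cX/\Delta}/t\,T^1_{\cX/\Delta}$ in $T^1_X$.

\begin{lem}[cf.~Greuel--Looijenga \cite{GL}]\label{gl}
If $\cX$ lies on the smoothing component $Z$, then $\dim T^1_{\cX/\Delta}/t\,T^1_{\cX/\Delta}\le\dim Z$.
\end{lem}

\begin{proof}
Let $\gamma\colon\Delta\to Z$ induce $\cX$. By versality, $T^1_{\cX/\Delta}$ is a quotient of the $\C\{t\}$-module of vector fields on $\Def(X,p)$ along $\gamma$. This module is free of rank $\dim Z$, because $\Def(X,p)$ is smooth at $\gamma(t)$ for $t\ne0$.
\end{proof}

The next argument was used for degenerations of $\PP^3$ in \cite{DeV,HoP}.

\begin{lem}\label{gor}
A smoothable isolated canonical 3-fold singularity is Gorenstein.
\end{lem}

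\begin{proof}
By \cite[Appendix]{Loo}, the smoothing is part of a flat projective family whose central fibre has no other singular point. The numbers $\chi(2K)$, $K^3$ and $\chi(\Oh)$ are constant in this family. Reid's formula \cite[\S10]{YPG} reads
\[\chi(2K)=\tfrac12K^3-3\chi(\Oh)+\sum\frac{b(r-b)}{2r},\]
where the sum is over the basket of a crepant terminal model. Hence the basket is empty and that model is Gorenstein. By the base point free theorem, $K_X$ is Cartier.
\end{proof}

\subsection{A vanishing theorem}
We use the following form of the logarithmic Akizuki--Nakano theorem.

\begin{thm}\label{van}
Let $\pi$ be a projective morphism from a complex manifold $Y$, and $D\subset Y$ a simple normal crossing divisor. Let $\Theta$ be a $\Q$-divisor supported on $D$ such that $\Theta-K_Y-D$ is $\pi$-ample. Then
\[R^1\pi_*\Oh_Y(\fl\Theta)=0\quad\text{and}\quad R^2\pi_*\big(T_Y(-\log D)(\fl\Theta)\big)=0.\]
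\end{thm}

These are two cases of the vanishing of $R^j\pi_*\Omega^i_Y(\log D)(\fl L)$ for $i+j>\dim Y$, where $L=\Theta-K_Y-D$. For projective $Y$, see \cite[Theorem 1.1]{HLWY}. Over a small Stein base, a Kawamata covering reduces the statement to integral $L$. The residue sequences then reduce it to $D=0$, which is Nakano's theorem \cite{Nak}.

\subsection{Some subspaces of $T^1_X$}\label{subspaces}
Let $\fc$ be an $\fm_p$-primary ideal and $c>0$ a rational number. Take a log resolution $\pi\colon\tX\to X$ of $\fc$ which is an isomorphism over $U$. Write $E=\pi^{-1}(p)$, $\fc\Oh_{\tX}=\Oh(-C)$ and
\[A=K_{\tX}+E-\pi^*K_X.\]
The coefficients of $A$ are the log discrepancies, so they are positive. We define
\[I(\fc^c)=\operatorname{im}\Big(H^1\big(\tX,T_{\tX}(-\log E)(\fl{A-cC})\big)\to H^1(U,T_U)=T^1_X\Big).\]
The sheaf here equals $\Omega^{n-1}_{\tX}(\log E)(\fl{-\pi^*K_X-cC})$. Logarithmic forms pull back, so the image can only grow on a higher resolution. We take $\tX$ high enough for the image to be maximal.

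The space $I(\fm_p^c)$ is independent of $c$ for small $c$, and we call it $I_p$. For Gorenstein $X$ it is the image of $H^1(\Omega^{n-1}_{\tX}(\log E)(-E))$, as in \cite{NS,FL}.

A \emph{Koll\'ar component} is a prime divisor $S$ extracted by a morphism $X_S\to X$ such that $S$ is the whole exceptional locus and lies over $p$, the pair $(X_S,S)$ is plt, and $-S$ is relatively ample. We need two facts about them.
\begin{itemize}
\item The log canonical threshold of any $\fm_p$-primary ideal is computed by a Koll\'ar component; see the proof of \cite[Lemma 1]{Xu}, and \cite[\S2.3]{LX}.
\item The graded ring of the valuation $\ord_S$ is a finitely generated normal domain \cite[\S2.4]{LX}.
\end{itemize}
Put $a=A_X(S)$ and $\fa_M=\{h:\ord_Sh\ge M\}$, with $M$ sufficiently divisible. We define
\[I_S=I(\fa_M^{a/M}).\]
In this case $cC=aS^*$, where $S^*$ is the pullback of $S$ from $X_S$. Since $(X_S,S)$ is log canonical, $A-aS^*\ge0$. Therefore
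\begin{equation}\label{es}
\text{the image of }H^1(\tX,T_{\tX}(-\log E))\text{ lies in both }I_S\text{ and }I_p
\end{equation}
for any log resolution $\tX$ of $\fa_M\fm_p$.

\subsection{Lifting to a deformation}\label{lifting}
Let $\cX\to\Delta$ be either a smoothing of $X$ or the product $X\times\Delta$. Put $\Sigma=\{p\}$ in the first case and $\Sigma=\{p\}\times\Delta$ in the second. Let $\fb$ be an ideal with zero set $\Sigma$, and $\pi\colon\cY\to\cX$ a log resolution of $X$ and $\fb$, composed of blowups over $\Sigma$. Let $\tX$ be the strict transform of $X$, and write
\[D=\tX+\pi^{-1}(\Sigma),\qquad\fb\Oh_\cY=\Oh(-B),\qquad\cA=K_\cY+D-\pi^*(K_\cX+X).\]
The vector bundle $\cT$ is defined by the exact sequence
\begin{equation}\label{rel}
0\to\cT\to T_\cY(-\log D)\to\Oh_\cY\to0,
\end{equation}
where the last map is $\xi\mapsto\xi(t)/t$.

\begin{prop}\label{lift}
Let $c>0$ be rational.
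\begin{itemize}
\item[\rm(i)] $H^1(\cY,\Oh(\fl{\cA-cB}))=0$.
\item[\rm(ii)] If $\cY$ is high enough, then the image of $H^1(\cY,\cT(\fl{\cA-cB}))$ in $T^1_X$ is $I((\fb\Oh_X)^c)$.
\end{itemize}
\end{prop}

\begin{proof}
Choose an effective divisor $N$ over $\Sigma$ with $-N$ relatively ample. For $1\gg\epsilon\gg\epsilon'\gg\epsilon''\ge0$, put
\[\Theta=\cA-(1-\epsilon)cB-\epsilon'N-\epsilon''\tX.\]
As $-B$ is $\pi$-nef, $\Theta-K_\cY-D$ is $\pi$-ample. If $\epsilon''=0$ then $\fl\Theta=\fl{\cA-cB}$, and Theorem \ref{van} gives (i).

If $\epsilon''>0$ then $\fl\Theta=\fl{\cA-cB}-\tX$. Theorem \ref{van} and \eqref{rel} give $H^2(\cY,\cT(\fl\Theta))=0$. Hence restriction to $\tX$ is surjective on $H^1(\cT(\fl{\cA-cB}))$. Finally, $\tX$ has multiplicity one in the central fibre, so $\cT|_{\tX}=T_{\tX}(-\log E)$, and $\cA|_{\tX}=A$ by adjunction.
\end{proof}

\begin{cor}\label{semi}
\begin{itemize}
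\item[\rm(i)] Every smoothing component $Z$ satisfies $\dim Z\ge\dim I_p$.
\item[\rm(ii)] Let $\fb$ be an ideal on $X\times\Delta$ with zero set $\{p\}\times\Delta$, and $\fc_t$ its restriction to the fibre over $t$. Then $\dim I(\fc_t^c)\ge\dim I(\fc_0^c)$ for small $t$.
\end{itemize}
\end{cor}

\begin{proof}
For a smoothing on $Z$, Proposition \ref{lift} shows that $I_p$ lies in the image of $T^1_{\cX/\Delta}$. Thus (i) follows from Lemma \ref{gl}.

For (ii), lift a basis of $I(\fc_0^c)$ to $\cY$. Restricting the lifts to $U\times\Delta$ gives holomorphic maps $\Delta\to T^1_X$, whose values are linearly independent for small $t$. These values lie in $I(\fc_t^c)$, because the fibre $\cY_t$ is a log resolution of $\fc_t$ for $t\ne0$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{klt} and \ref{higher}}\label{global}

In this section $X$ is a Fano variety. The Leray spectral sequence of the inclusion $j\colon X_{\rm reg}\to X$ gives an exact sequence
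\[T^1_X=H^1(X_{\rm reg},T)\to\bigoplus_{q\in\Sing X}T^1_{X,q}\xrightarrow{\ \ob\ }H^2(X,T_X).\]
Let $\Lambda_p\subset|{-K_X}|$ be the linear system of divisors passing through a point $p$. We call $p$ \emph{accessible} if $\Lambda_p$ is non-empty and one of the following holds:
\begin{itemize}
\item[(a)] the base locus of $\Lambda_p$ is finite;
\item[(b)] $n=3$, and the fixed part of $\Lambda_p$ is reduced and has normal crossings outside a finite set.
\end{itemize}

\subsection{The obstruction space}

\begin{prop}\label{onto}
Let $p$ be an accessible point which is not terminal. Then there is a Koll\'ar component $S$ over $p$ such that $A_X(S)\le\ord_S(\fm_p)$ and
\[\ob\Big(I_S\oplus\bigoplus_{q\ne p}I_q\Big)=H^2(X,T_X).\]
\end{prop}

\begin{proof}
We first choose $S$. There is a prime divisor $S_0$ over $p$ with $A_X(S_0)\le1$. For $H\in\Lambda_p$, the number $A_X(S_0)-\ord_{S_0}H$ is an integer because $K_X+H\sim0$. It is less than $1$, so $\ord_{S_0}H\ge A_X(S_0)$.

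Let $r$ be the index of $K_X$ at $p$. Let $\fa$ be generated by $\fm_p^r$ and the local equations of $rH$ for $H\in\Lambda_p$. The divisor $S_0$ shows that $\lct(\fa)\le1/r$. We take $S$ to be a Koll\'ar component computing $\lct(\fa)$. Then $a=A_X(S)$ satisfies $a\le\ord_S(\fm_p)$, and $a\le\ord_SH$ for all $H\in\Lambda_p$.

Take a log resolution $\pi\colon\tX\to X$ which dominates $X_S$ and is an isomorphism over $X_{\rm reg}$, with $E$ and $A$ as in \S\ref{subspaces}. Write
\[\pi^*\Lambda_p=\Lambda+W+\Gamma.\]
Here $\Lambda$ has no fixed component, $W$ is the strict transform of the fixed part of $\Lambda_p$, and $\Gamma$ is an effective $\Q$-divisor supported on $E$. By the choice of $S$ we have $\Gamma\ge aS^*$. In case (a) we also arrange that $\Lambda$ has no base point on $E$. In both cases, the set
\[\Sigma=\operatorname{Bs}\Lambda\cup\Sing W\cup(W\cap E)\]
has dimension $\le1$.

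Choose an effective $\Q$-divisor $N$ with support $E$ such that $-\pi^*K_X-N$ is ample. For small $\epsilon>0$, put
\[\Gamma'=(1-\epsilon)\Gamma+\epsilon N,\qquad\cG=T_{\tX}(-\log E)(\fl{A-\Gamma'}).\]
We claim that $H^2(\tX,\cG)=0$. By Serre duality, this means that $H^{n-2}(\tX,\cH)=0$, where
\[\cH=\Omega^1_{\tX}(\log E)(\ce{\pi^*K_X+\Gamma'}-E).\]

Let $\mu\colon Y\to\tX$ be a log resolution of $\Lambda$ and $E+W$ which is an isomorphism outside $\Sigma$. Let $D$ be the union of its exceptional divisor and the strict transforms of $E$ and $W$. The system $\mu^*\pi^*\Lambda_p$ is the sum of a free system and a fixed part $\Gamma_Y\ge\mu^*(\Gamma+W)$. Choose an effective $\Q$-divisor $N'$, whose support is the exceptional divisor of $\mu$, such that $-\mu^*(\pi^*K_X+N)-N'$ is ample. Put
\[\Gamma'_Y=(1-\epsilon)\Gamma_Y+\epsilon(\mu^*N+N'),\qquad\cH_Y=\Omega^1_Y(\log D)(\ce{\mu^*\pi^*K_X+\Gamma'_Y}-D).\]
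Then $-\mu^*\pi^*K_X-\Gamma'_Y$ is ample. Theorem \ref{van} and Serre duality give $H^{n-2}(Y,\cH_Y)=0$.

The integral divisor $\mu^*(\ce{\pi^*K_X+\Gamma'}-E)$ is strictly smaller than $\mu^*\pi^*K_X+\Gamma'_Y$ along every component of $D$. Hence there is a pullback map $\mu^*\cH\to\cH_Y$. Over $\tX\setminus\Sigma$ it is the inclusion $\cH\subset\cH(\log W)$, because $W$ is reduced. Therefore any class $\eta\in H^{n-2}(\tX,\cH)$ maps to zero in $H^{n-2}(\tX\setminus\Sigma,\cH(\log W))$.

We deduce that $\eta$ vanishes on $\tX\setminus\Sigma$. This is clear if $W=0$. Otherwise $n=3$, and the restriction of $\eta$ is the coboundary of a residue
\[\rho\in H^0(W\setminus\Sigma,\omega_X|_W).\]
Consider a small ball in $\tX\setminus E$ on which $W$ has normal crossings. The class $\eta$ vanishes on the ball, so $\rho$ is the residue of a section of $\cH(\log W)$ defined there outside $\Sigma$. This sheaf is locally free, so the section extends across $\Sigma$. It follows that $\rho$ is regular on the normalisation of $\pi(W)$, outside a finite set. Since $-K_X$ is ample, $\rho=0$.

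Now $\cH$ is locally free and $\Sigma$ has codimension $\ge n-1$, so $H^{n-2}_\Sigma(\tX,\cH)=0$. Thus $\eta=0$, which proves the claim.

The map $\pi_*\cG\to T_X$ is an isomorphism outside a finite set. By the claim and the Leray spectral sequence, the map
\[H^0(X,R^1\pi_*\cG)\to H^2(X,\pi_*\cG)=H^2(X,T_X)\]
is surjective. It factors through $\ob$, by naturality for $R\pi_*\cG\to Rj_*T$. For small $\epsilon$ we have $\fl{A-\Gamma'}\le\fl{A-aS^*}$, so $(R^1\pi_*\cG)_p$ maps into $I_S$. All coefficients of $\Gamma'$ are positive, so $(R^1\pi_*\cG)_q$ maps into $I_q$ for every $q$.
\end{proof}

\subsection{The dimension count}\label{count}
The following lemma is standard obstruction theory.

\begin{lem}\label{eqs}
Let $B$ be the base of a versal deformation of $X$, and let $\psi\colon B\to\prod\Def(X,q)$ induce the local deformations. Put $\kappa=\dim\ker d\psi$. For any closed subgerm $Z\subset\prod\Def(X,q)$, we have
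\[\dim\psi^{-1}(Z)\ge\dim Z+\kappa-h^2(X,T_X).\]
\end{lem}

\begin{proof}
Let $R$ be the complete local ring of $\prod\Def(X,q)$. Write $\widehat\Oh_B=P/J$, where $P=R[[z_1,\dots,z_\kappa]]$ and $J\subset\fm_RP+\fm_P^2$. The local deformations are defined over $P$. The obstruction to gluing them over $P/\fm_PJ$, extending the family over $P/J$, lies in $H^2(T_X)\otimes J/\fm_PJ$.

Let $J'\subset J$ be generated by $\fm_PJ$ and the components of this obstruction. The gluing is possible over $P/J'$, so versality gives an $R$-algebra section of $P/J'\to P/J$. This section is surjective because $J\subset\fm_RP+\fm_P^2$. Hence $J'=J$, and $J$ is generated by $h^2(T_X)$ elements.
\end{proof}

Choose a smoothing component $Z_p$ at each singular point of $X$. Let $V$ be an irreducible component of the preimage of $\prod Z_p$ in $\Def(X)$, with its reduced structure.

\begin{prop}\label{general}
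For very general $y\in V$, the singular points of the fibre $X_y$ are smoothable, and every accessible point of $X_y$ is terminal.
\end{prop}

\begin{proof}
We take $y$ to be a smooth point of $V$ which lies on no other component of the preimage. We also require that every ideal of finite colength on $X_y$ extends over a neighbourhood of $y$ in $V$, together with a simultaneous log resolution. This holds for very general $y$. Indeed, the relative Hilbert schemes of points are covered by countably many manifolds over which such resolutions exist. By Sard's theorem, we may take $y$ to be a regular value of all their projections to $V$.

By openness of versality, $B=(\Def(X),y)$ is versal for $X_y$. Likewise, at the image of $y$, the space $\prod\Def(X,p)$ is the product of $\prod_q\Def(X_y,q)$ and a smooth factor. A branch of $\prod Z_p$ at that point corresponds to a product $\prod Z_q$ of smoothing components of the singular points $q$ of $X_y$. This proves the first assertion. The preimage of $\prod Z_q$ in $B$ lies in $V$, so Lemma \ref{eqs} gives
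\begin{equation}\label{lower}
\dim V\ge\sum_q\dim Z_q+\kappa-h^2(T_{X_y}).
\end{equation}
Let $L$ be the image of $T_yV$ in $\bigoplus T^1_{X_y,q}$. Then $\ob(L)=0$, and
\begin{equation}\label{upper}
\dim V\le\kappa+\dim L.
\end{equation}

Suppose that $p\in X_y$ is accessible and not terminal. Take $S$ as in Proposition \ref{onto}, and put $I=I_S\oplus\bigoplus_{q\ne p}I_q$. By the choice of $y$, a log resolution of $\fa_M\prod\fm_q$ deforms over $V$, together with its exceptional divisor. Hence $L\subset I$ by \eqref{es}. Since $\ob$ maps $I$ onto $H^2(T_{X_y})$ and kills $L$, we obtain
\[\dim L+h^2(T_{X_y})\le\dim I<\sum_q\dim Z_q.\]
The second inequality is Theorem \ref{dim} at $p$, and Corollary \ref{semi}(i) at the other points. This contradicts \eqref{lower} and \eqref{upper}.
\end{proof}

\subsection{Accessible points}

\begin{lem}\label{access}
On a Gorenstein Fano 3-fold $X$, every non-terminal isolated singular point $p$ is accessible.
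\end{lem}

\begin{proof}
A general $D\in|{-K_X}|$ is a K3 surface with Du Val singularities \cite{Rei,Amb}. An isolated singular point on $D$ is compound Du Val, hence terminal, so $p\notin D$. As $H^1(\Oh_X)=0$, restriction identifies $\Lambda_p$ with the complete linear system $|{-K_X}|_D|$, which is non-empty.

By Saint-Donat \cite{SD}, applied on the minimal resolution of $D$, there are two possibilities. Either this system has no fixed curve, or its fixed part is a single smooth rational curve $C$, with multiplicity one, in the smooth locus of $D$.

Suppose that the fixed part $W$ of $\Lambda_p$ is nonzero. Since $D$ is ample, $W$ meets $D$, and so $W|_D=C$. Then $X$ and $W$ are smooth along $W\cap D$. Using ampleness again, we see that $W$ is reduced and has only finitely many singular points.
\end{proof}

\subsection{End of the proofs}
We keep the notation $V$ and $y$ of \S\ref{count}.

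\begin{proof}[Proof of Theorem \ref{higher}]
The system $|{-K_{X_y}}|$ is free, because $H^1(X,-K_X)=0$. It defines a finite morphism, so every point of $X_y$ is accessible. Proposition \ref{general} shows that $X_y$ is terminal.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{klt}]
A smoothing of $X$ smooths each singular point, so it suffices to show that $V$ is a smoothing component.

We first check that $X_y$ is Gorenstein. In Theorem \ref{main}, this is Lemma \ref{gor}. In Theorem \ref{klt}, all sections of $-K_X$ extend to nearby fibres, since $H^1(X,-K_X)=0$. Hence any limit of the fixed parts of nearby anticanonical systems is contained in the fixed part of $|{-K_X}|$. The hypothesis on the fixed part $W$ says that $(X,W)$ is log canonical outside a finite set. This is an open condition, so $X_y$ satisfies it too. A non-Gorenstein point $p\in X_y$ would have $\Lambda_p=|{-K_{X_y}}|$, and so would be accessible. By Proposition \ref{general} it would be terminal and smoothable, contrary to Lemma \ref{gor}.

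By Lemma \ref{access} and Proposition \ref{general}, $X_y$ is now Gorenstein and terminal. Its singular points are hypersurface singularities, so $\prod\Def(X,p)$ is smooth at the image of $y$, and coincides there with $\prod Z_p$. Thus $V$ contains a neighbourhood of $y$ in $\Def(X)$. By Namikawa \cite[Theorem 11]{Nam}, a Gorenstein terminal Fano 3-fold is smoothable. Therefore $V$ is a smoothing component.
\end{proof}

\section{Some special Fano 3-folds}\label{special}

\subsection{An explicit criterion}

\begin{cor}
Let $X$ be a Fano 3-fold with isolated singularities. Suppose that each singular point is either Gorenstein of embedding dimension $\le6$, or the anticanonical cone over a smooth del Pezzo surface. Then $X$ is smoothable if and only if it has no cone over $\PP^2$ or $\mathbb F_1$.
\end{cor}

\begin{proof}
The singularities of the first kind are complete intersections or Pfaffian, and are smoothable \cite{KL}. The anticanonical cone over a del Pezzo surface is smoothable except for $\PP^2$ and $\mathbb F_1$ \cite{Alt,Gro}. Now apply Theorem \ref{main}.
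\end{proof}

\subsection{Fano 3-folds with many smoothings}
The cone over the del Pezzo surface $Y$ of degree 6 has two smoothing components \cite{Alt}; compare \cite[\S4]{CS}. Their Milnor fibres are the complements of $Y$ in $(\PP^1)^3$ and in the flag 3-fold, with Euler numbers $2$ and $0$. Theorem \ref{main} lets us choose between them independently at each point.

\begin{cor}
Let $X$ be a Fano 3-fold with smoothable isolated canonical singularities, of which $k$ are cones over $Y$. Then $\Def(X)$ has at least $2^k$ smoothing components, and $X$ deforms to smooth Fano 3-folds with at least $k+1$ different Euler numbers.
\end{cor}

\subsection{The anticanonical degree}
Combining Theorem \ref{main} with the classification of smooth Fano 3-folds \cite{MM} gives a global restriction from local hypotheses.

\begin{cor}
If a Fano 3-fold $X$ has only smoothable isolated canonical singularities, then $(-K_X)^3$ is an even integer, at most $64$ and different from $58$ and $60$.
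\end{cor}

For example, $\PP(1,1,1,3)$ has degree $72$, and its canonical singular point is rigid.

\section{On the dimension of smoothing components}\label{local}

We return to a germ $(X,p)$ and prove Theorem \ref{dim}. The idea is as follows. If $\dim Z\le\dim I_S$, then every first order deformation of a smoothing respects the weights defined by $S$. But the deformation given by $\partial/\partial t$ cannot do so, because these weights do not persist on a smooth fibre.

\subsection{Adapted equations}
Give the variables $x_1,\dots,x_N$ positive integer weights $w_i$, and fix positive integers $d_1,\dots,d_m$. Equations $f_1,\dots,f_m$ for an $n$-dimensional germ $(X,0)\subset\C^N$ are \emph{adapted} if
\begin{itemize}
\item every monomial of $f_j$ has weight $\ge d_j$, and
\item the parts of weight $d_j$ define a normal domain $R$ of dimension $n$.
\end{itemize}
The graded ring of the weight filtration on $\Oh_X$ is an $n$-dimensional quotient of $R$, so it equals $R$. Hence the weighted order is a divisorial valuation $v$ on $\Oh_X$.

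Write $u^wx=(u^{w_i}x_i)$. The equations $u^{-d_j}f_j(u^wx)=0$ define the degeneration of $X$ to $\Spec R$, and $v(h)$ is the order of $h(u^wx)$ along $u=0$. If $\omega$ generates $\Oh(rK_X)$, then
\begin{equation}\label{order}
\text{the pullback of $\omega$, as a relative form, has order $rA_X(v)$ along $u=0$.}
\end{equation}
To see this, take coordinates $z_i$ at the generic point of the divisor $\{z_1=0\}$ defining $v$. The form $z_1^{-1}dz_1\wedge\dots\wedge dz_n$ pulls back with order zero, because the initial forms of the $z_i$ are algebraically independent. The same argument applies to pairs.

\begin{lem}\label{weights}
Let $f$ be adapted equations for a log terminal germ $X$, with valuation $v$. Let $F(x,t)$ define a $\Q$-Gorenstein deformation $\cX$ of $X$, with $F(x,0)=f$. Give $t$ the weight $\tau\in\{0,1\}$, and suppose that every monomial of $F_j$ has weight $\ge d_j$.
\begin{itemize}
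\item[\rm(i)] If $\tau=0$, then for small $t$ the equations $F(\cdot,t)$ are adapted for $(X_t,0)$, and their valuation has log discrepancy $A_X(v)$.
\item[\rm(ii)] If $\tau=1$, then the equations $F$ are adapted for $\cX$, and their valuation $\tilde v$ satisfies $A_{(\cX,X)}(\tilde v)=A_X(v)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\cW\subset\C^N\times\C^2_{t,u}$ be the germ at the origin defined by the functions $u^{-d_j}F_j(u^wx,u^\tau t)$. Its fibre over $t=u=0$ is $\Spec R$. Where $u\ne0$ it is an open subset of $\cX\times\C^*$, and it contains the $u$-axis. Thus $\dim\cW\ge n+2$.

Recall that a Noetherian local ring $O$ is a domain if $O/zO$ is a domain of smaller dimension for some $z\in\fm_O$. Indeed, a minimal prime $\mathfrak p$ of maximal dimension lies in $zO$ and does not contain $z$, so $\mathfrak p=z\mathfrak p=0$. Applying this twice, we find that $u,t$ is a regular sequence on $\cW$. Hence $\cW$ is flat over $\C^2$, with normal central fibre. It follows that the nearby fibres and the divisor $\{u=0\}$ are normal near the origin. A positively graded ring which is normal at the vertex is a normal domain. This proves adaptedness in both cases.

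Let $\omega$ generate $\Oh(rK_{\cX/\Delta})$. At a smooth point of $\Spec R$, the map $\cW\to\C^2$ is smooth. Near that point, the pullback of $\omega$ is a meromorphic relative form without zeros or poles outside $u=0$. So it is $u^k$ times a generator, for some integer $k$. Restricting to $t=0$ gives $k=rA_X(v)$, by \eqref{order}. For (i), apply \eqref{order} to the other values of $t$. For (ii), apply it to the form $\omega\otimes(dt/t)^r$ on $\cX$.
\end{proof}

\subsection{Proof of Theorem \ref{dim}}
Put $a=A_X(S)$. Choose $x_1,\dots,x_N\in\fm_p$ whose initial forms generate the graded ring of $\ord_S$, and put $w_i=\ord_Sx_i$. These functions embed $X$ in $\C^N$. Lifting homogeneous generators of the relations gives adapted equations $f_j$, with valuation $\ord_S$. By hypothesis, $a<n\min w_i$.

Let $F(x,t)$ be the equations of a smoothing on $Z$, with $F(x,0)=f$. Suppose, for a contradiction, that $\dim Z\le\dim I_S$.

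\medskip\noindent\emph{Step 1: changes of coordinates.}
Put $d=\max d_j$. Consider pairs $g=(\varphi,Q)$, where $\varphi\colon\C^N\to\C^N$ is a map and $Q$ is an $m\times m$ matrix, both with polynomial entries of degree $\le d$ in $x$. Let $\fG$ be a small neighbourhood of $g_0=(\mathrm{id},1)$ in the affine space of such pairs. Define
\[F^g(x,t)=Q(x)F(\varphi(x),t),\qquad F^g_j=\sum_\alpha c_{j\alpha}(t,g)\,x^\alpha.\]
Call $(j,\alpha)$ \emph{low} if $k_{j\alpha}=d_j-\sum w_i\alpha_i$ is positive. A low monomial has degree $<d$. Let $\fV\subset\Delta\times\fG$ be the common zero set of the low coefficients. It contains $(0,g_0)$.

Take any arc $s\mapsto(t(s),g(s))$ in $\fV$ through $(0,g_0)$. By Lemma \ref{weights}(i), for small $s$ the germ of $X_{t(s)}$ at $\varphi_s(0)$ has adapted equations, and their valuation $v_s$ has log discrepancy $a$. At a smooth point, we would have $a\ge n\,v_s(\fm)\ge n\min w_i$, which is false. Hence $t(s)=0$ and $\varphi_s(0)=p$. In particular,
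\begin{equation}\label{tzero}
t=0\text{ on }\fV\text{ near }(0,g_0).
\end{equation}
Fix a sufficiently divisible $M$. Let $\fc_s\subset\Oh_{X,p}$ be generated by the powers $x_i^{M/w_i}$ of the coordinates given by $g(s)$. The ideals $\fc_0$ and $\fa_M$ have the same integral closure. Corollary \ref{semi}(ii) therefore gives
\begin{equation}\label{big}
\dim I(\fc_s^{a/M})\ge\dim I_S\ge\dim Z\qquad\text{for small }s.
\end{equation}

\medskip\noindent\emph{Step 2: the choice of a smoothing.}
Introduce a variable $u$, and a variable $y_{j\alpha}$ for each low pair. Let $\fB$ be the normalisation of the closure of
\[\big\{(t,g,u,y):\ u\ne0,\quad c_{j\alpha}(t,g)=u^{k_{j\alpha}}y_{j\alpha}\ \text{ for all low }(j,\alpha)\big\}.\]
Where $u\ne0$, the functions $(t,g,u)$ are coordinates on $\fB$. The closure contains $(0,g_0,0,0)$. Let $o\in\fB$ lie over this point, and let $\fB_0$ be an irreducible component of the divisor $\{u=0\}$ in the germ $(\fB,o)$. It maps to $\fV$, so $t=0$ on $\fB_0$ by \eqref{tzero}. Consequently the map $(g,y)$ is finite on $\fB_0$, and is generically an immersion.

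At a general point $b\in\fB_0$, the space $\fB$ therefore has local coordinates $e,s_1,\dots,s_l$ such that
\begin{equation}\label{coords}
u=e^\mu,\qquad t=e^\nu\cdot(\text{unit}),\qquad\mu,\nu\ge1,
\end{equation}
and each $s_i$ is one of the coordinates of $g$ or $y$. We choose $b$ close to $o$ on an arc in $\fB_0$ through $o$. Then Step 1 applies to $g(b)$. We write $v_b$ and $\fc_b$ for its valuation and its ideal.

Let $\beta$ be the arc through $b$ on which the $s_i$ are constant, with parameter $e$. The equations
\[F'(x,e)=F^{g(e)}(x,t(e))\]
along $\beta$ define a smoothing $\cX'$ of $X$ over the $e$-disc $\Delta'$, which again lies on $Z$. From now on, give $x_i$ the weight $\mu w_i$ and $e$ the weight $1$. A low coefficient $c_{j\alpha}$ is divisible by $e^{\mu k_{j\alpha}}$ along $\beta$. Hence every monomial of $F'_j$ has weight $\ge\mu d_j$. We apply Lemma \ref{weights}(ii) to the valuation $\mu v_b$. It shows that the weighted order on $\cX'$ is a divisorial valuation $\tilde v$, with
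\[\tilde v(e)=1\qquad\text{and}\qquad A_{(\cX',X)}(\tilde v)=\mu a.\]

\medskip\noindent\emph{Step 3: every class in $T^1_{\cX'/\Delta'}$ has a representative $(G_j)$ of weights $\ge\mu d_j$.}
Apply \S\ref{lifting} to $\cX'$ and the ideal $\fb=(x_1^{M/w_1},\dots,x_N^{M/w_N},e^{\mu M})$, which restricts to $\fc_b$ on $X$. Choose $\cY$ high enough that it also extracts $\tilde v$, and put $B'=B/M$. Along the divisor of $\tilde v$, the coefficient of $B'$ is $\mu$ and that of $\cA$ is $\mu a$.

By Proposition \ref{lift}(ii) and \eqref{big}, the image of
\[H^1(\cY,\cT(\fl{\cA-aB'}))\to T^1_{\cX'/\Delta'}\]
has dimension $\ge\dim Z$ modulo $e\,T^1_{\cX'/\Delta'}$. By Lemma \ref{gl} and Nakayama's lemma, this map is surjective.

So any class is given by a cocycle $(\xi_{\lambda\lambda'})$ of $\cT(\fl{\cA-aB'})$ on a Stein cover of $\cY$. The function $x_i$ lies in the ideal $\Oh(-\ce{w_iB'})$, which is preserved by logarithmic vector fields. Hence $\xi_{\lambda\lambda'}(x_i)$ is a cocycle of $\Oh(\fl{\cA-(a+w_i)B'})$. By Proposition \ref{lift}(i), it is the coboundary of a cochain $(h_{i\lambda})$ of the same sheaf. On a chart meeting the divisor of $\tilde v$, we have
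\[\tilde v(h_{i\lambda})\ge(a+w_i)\mu-\mu a=\mu w_i,\qquad\tilde v(\partial F'_j/\partial x_i)\ge\mu(d_j-w_i).\]
Formula \eqref{cech} gives functions $G_j$ on $\cX'\setminus\{p\}$, which extend to $\cX'$ by normality and satisfy $\tilde v(G_j)\ge\mu d_j$. Since $\tilde v$ is the weighted order, $G_j$ is represented by a power series whose monomials all have weight $\ge\mu d_j$.

\medskip\noindent\emph{Step 4: the contradiction.}
This step follows the pattern of Teissier's idealistic Bertini theorem \cite{Tei}. The tuple $\partial F^g/\partial t$, evaluated along $\beta$, is a first order deformation of $\cX'/\Delta'$. By Step 3,
\begin{equation}\label{triv}
\frac{\partial F^g}{\partial t}+\xi(F')+PF'=G,
\end{equation}
where $\xi$, $P$ and $G$ are holomorphic in $(x,e)$, and $G_j$ has weight $\ge\mu d_j$.

The derivative of $F^g$ in the direction
\[\dot\varphi=d\varphi\cdot\xi,\qquad\dot Q=\xi(Q)+PQ\]
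is $\xi(F^g)+PF^g$. Truncating $\dot\varphi$ and $\dot Q$ in degree $d$ does not change the low coefficients of this derivative, and gives a tangent vector $\dot g(e)$ to $\fG$ which is holomorphic in $e$.

For $e\ne0$, define a tangent vector $\theta$ to $\fB$ at $\beta(e)$ by
\[\theta(t)=1,\qquad\theta(g)=\dot g(e),\qquad\theta(u)=0.\]
By \eqref{triv}, for each low pair, $\theta(c_{j\alpha})$ is the coefficient of $x^\alpha$ in $G_j$. This coefficient is divisible by $e^{\mu k_{j\alpha}}=u^{k_{j\alpha}}$. Hence $\theta(y_{j\alpha})$ is bounded as $e\to0$, and so every $\theta(s_i)$ is bounded. Moreover $\theta(e)=0$, because $u=e^\mu$. By \eqref{coords},
\[1=\theta(t)=\sum_i\theta(s_i)\frac{\partial t}{\partial s_i}=O(e^\nu),\]
which is impossible. This proves Theorem \ref{dim}.\qed

\subsection{Remaining cases}
We do not know whether the hypothesis on $|{-K_X}|$ in Theorem \ref{klt} can be dropped. It is needed because Theorem \ref{dim} concerns $I_S$ rather than the larger space $I_p$. This suggests a local question:
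\begin{quote}
Is $\dim Z>\dim I_p$ for every smoothing component $Z$ of an isolated log terminal 3-fold singularity?
\end{quote}
For non-isolated singularities, Theorem \ref{main} fails by \cite{Pet}. It would be interesting to know whether it holds when the singular locus contains no curve of anticanonical degree one.

\end{document}
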